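\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[The H\'enon map at the first bifurcation: the phase diagram]
{Equilibrium measures for the H\'enon map at the first bifurcation:\\ a phase transition at Jacobian one, and at no other}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all Jacobians $b\neq0$ and all $t\in\mathbb R$ for which the H\'enon map at the first bifurcation has an equilibrium measure for $-t\log J^u$. For the area-preserving map $b=1$ there is a finite $t_c$ such that the equilibrium measure exists and is unique for $t\le t_c$, and does not exist for $t>t_c$. The pressure has a first order phase transition at $t_c$, and its left branch is $C^\infty$ but has no analytic continuation. For every other Jacobian there is a unique equilibrium measure for each $t$, and the pressure is real analytic.
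\end{abstract}
\maketitle

\section{Introduction}
When a horseshoe reaches the boundary of uniform hyperbolicity, one would like to know how much of the theory of Sinai, Ruelle and Bowen it retains. The basic test case is the H\'enon family
\[f_{a,b}\colon(x,y)\mapsto(x^2-a-by,\,x),\qquad b=\det Df_{a,b}\neq0.\]
For large $a$ the non-wandering set is a hyperbolic horseshoe \cite{DN}. The \emph{first bifurcation parameter} $a^*=a^*(b)$ is the least number such that this holds for all $a>a^*$. At $a^*$ there is one orbit of tangency. This was shown in \cite{BS1,BS2,CLR} for small $|b|$, and by Arai \& Ishii \cite{AI} for all $b$ with computer assistance. For instance $a^*(1)=5.699\ldots$

Write $f=f_{a^*,b}$, let $\Omega$ be its non-wandering set, and let $\mathcal M(f)$ be the set of invariant Borel probability measures. Let $E^u(z)$ be the direction at $z$ that is exponentially contracted by backward iteration, and put $J^u(z)=\|Df|E^u(z)\|$. This makes sense almost everywhere for each $\mu\in\mathcal M(f)$ (Proposition \ref{formula}). Set
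\[\lambda^u(\mu)=\int\log J^ud\mu,\qquad F_t(\mu)=h(\mu)-t\lambda^u(\mu),\qquad P(t)=\sup_{\mu\in\mathcal M(f)}F_t(\mu),\]
where $h$ is the entropy. A measure attaining the supremum is an \emph{equilibrium measure} for $\varphi_t=-t\log J^u$. The tangency makes $\varphi_t$ discontinuous, so the supremum need not be attained.

Senti \& Takahasi \cite{ST1} proved that it is attained if $|b|$ is small and $t$ is below a threshold $t_0$. (Their family is linearly conjugate to ours.) It is natural to expect that both restrictions can be removed. We show that this fails at exactly one Jacobian, and describe the failure. Let $Q=(q,q)$ and $P=(p,p)$, $p<0<q$, be the fixed saddles, and let $\alpha=\lambda^u(\delta_Q)$.

\begin{theorema}
Let $b=1$. There exists $t_c\in(2.2,\infty)$ such that:
\begin{itemize}
\item[(a)] for every $t\le t_c$ there is a unique equilibrium measure $\mu_t$ for $\varphi_t$, and its support is $\Omega$;
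\item[(b)] for $t>t_c$ there is no equilibrium measure for $\varphi_t$, and $P(t)=-t\alpha/2$. The infimum of $\lambda^u$ is $\alpha/2$ and is not attained;
\item[(c)] $P(t)$ is real analytic on $(-\infty,t_c)$ and its restriction to $(-\infty,t_c]$ is $C^\infty$. Its left derivative at $t_c$ is $-\lambda^u(\mu_{t_c})<-\alpha/2$;
\item[(d)] this restriction has no analytic continuation to a neighborhood of $t_c$.
\end{itemize}
\end{theorema}

\begin{theoremb}
Let $b\neq0,1$. For every $t\in\mathbb R$ there is a unique equilibrium measure for $\varphi_t$, and its support is $\Omega$. The function $P(t)$ is real analytic on $\mathbb R$.
\end{theoremb}

The closest earlier results assume strong dissipation. Uniqueness was proved in \cite{ST2} on any bounded interval in $(-1,\infty)$, with $|b|$ small depending on the interval. Takahasi \cite{T1} obtained existence for all $t$ when $b>0$ is small, and asked about uniqueness and about the orientation reversing case. He excluded freezing at negative $t$ in \cite{T2}. Arai, Ishii \& Takahasi \cite{AIT} proved $\inf\lambda^u<\alpha/2$ for small $b>0$, in contrast with Theorem A(b). Leplaideur \cite{L} studied a model horseshoe with a tangency which has analytic pressure and no Lyapunov minimizing measure. Uniqueness, though not existence, within a homoclinic class of a surface diffeomorphism is treated in \cite{BCS}. Low-temperature transitions are known for certain one-dimensional maps \cite{MS,CR}. The singularity in (d) is of the kind found in Fisher's droplet model \cite{F} and in the Ising model \cite{I}.

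The main difficulty is that there is no small parameter, so the binding arguments of \cite{ST1} are unavailable. We use instead an exact quadratic identity between an arbitrary orbit and the orbit of tangency. It yields a coding, by a square root contraction reminiscent of the anti-integrable limit \cite{SDM}, and a formula for $\lambda^u$.

The role of $b=1$ is as follows. Let $0<b\le1$ and let $\lambda=e^\alpha$. An orbit that spends $n$ steps near $Q$, passes the tangency, and spends $n'$ more steps near $Q$ loses a factor comparable to $((b/\lambda)^n+\lambda^{-n'})^{1/2}$ in its derivative. If $b<1$, the lengths can fluctuate while the exponent stays close to $\alpha/2$, and the resulting entropy prevents freezing. If $b=1$, every fluctuation has a cost. The outcome then depends on global constants of the map, and we have to estimate the exponents of all orbits to within a few percent. The numerical inequalities involved can be checked with a pocket calculator.

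The paper is organized as follows. In Sect.2 we construct the tangency and the coding. In Sect.3 we describe the potential symbolically and give a criterion for analyticity. In Sect.4 we estimate derivatives for $b=1$. In Sect.5 we prove the theorems. The Appendix supplies a periodic orbit needed when $b<0$.

\section{The dynamics}
In Sect.\ref{tan} we construct the orbit of tangency. In Sect.\ref{cod} we derive the identity and the coding. In Sect.\ref{near} we study close approaches to the tangency. We use the following conventions.
\begin{itemize}
\item The map $f_{a,b}^{-1}$ is linearly conjugate to $f_{a/b^2,1/b}$, and passing to the inverse changes $\lambda^u$ by the constant $\log|b|$. So we assume $0<c:=|b|\le1$.
\item An orbit is a sequence $x=(x_n)_{n\in\mathbb Z}$ with $x_{n+1}+bx_{n-1}=x_n^2-a$. The shift is $\sigma$, and $\Sigma=\{+,-\}^{\mathbb Z}$. Integers are called \emph{sites}, and a \emph{run} is a maximal string of equal signs.
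\item Constants $C$, and those implied by $\approx$ and $O(\cdot)$, may depend on $b$.
\end{itemize}

\subsection{The orbit of tangency}\label{tan}
Put $\omega^*_1=-$, $\omega^*_{-1}=-\sgn b$, and $\omega_k^*=+$, $\omega_{-k}^*=\sgn b$ for $k\ge2$. The parameter in the next proposition is identified with the first bifurcation in Sect.\ref{cod}.

\begin{prop}\label{tangency}
There exist $a^*>2+c$, a bounded orbit $\zeta$ for $a=a^*$, and a solution of $\eta_{k-1}+b\eta_{k+1}=2\zeta_k\eta_k$ such that $\eta_0=1$, $|\zeta_0|\le c/2$, and
\[\omega_k^*\zeta_k\ge c,\qquad -(2/3)^{|k|}\le\eta_k<0\qquad(k\ne0).\]
\end{prop}
\begin{proof}
For $n\ne0$ write $n'=n+\sgn n$, $\zeta_n=\omega_n^*u_n$ and $g_n=\omega_n^*\gamma_n$. Put $\zeta_0=b(g_1+g_{-1})/2$. We solve
\begin{equation}\label{system}
a=\zeta_0^2+u_1+cu_{-1},\qquad u_n^2=a+\zeta_{n+1}+b\zeta_{n-1},\qquad g_n=(2\zeta_n-bg_{n'})^{-1},
\end{equation}
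and take $\eta_k=g_1\cdots g_k$, $\eta_{-k}=b^kg_{-1}\cdots g_{-k}$.

Let $m_n=\sqrt2$ if $|n|=1$, or if $b>0$ and $|n|\ge3$. Otherwise let $m_n=1$ for $n>0$ and $m_n=c$ for $n<0$. Consider the compact convex set
\[2+c\le a\le50,\qquad m_n\le u_n\le10,\qquad 0\le\gamma_n\le2/(3m_n).\]
Use \eqref{system} to define a map on it, replacing the first two right-hand sides by their maxima with $2+c$ and $m_n^2$. The terms $2\zeta_n$ and $-bg_{n'}$ have opposite signs only if $b>0$, $|n|\ge2$ or $b<0$, $|n|=1$, and then $c\gamma_{n'}\le m_n/2$. So the set is mapped into itself, and the Schauder--Tychonoff theorem gives a fixed point.

The maxima are inactive there. Indeed $U=\sup u_n$ satisfies $U^2\le a+(1+c)U$, so $U\le a$. Of the terms $\zeta_{n+1}$, $b\zeta_{n-1}$, one is $u_{n'}$ (if $n>0$) or $cu_{n'}$ (if $n<0$). The other is $\ge-a$, and is $\ge-c/2$ when $m_n=\sqrt2$. Thus the second equation holds. Next, $u=\inf_{n\ge2}u_n\geq1$ satisfies $u^2-u\ge(1-c)a$, so $u\ge2-c$. Hence $u_1^2\ge4-c^2/2$ and $u_1+cu_{-1}\ge2-c/4+\sqrt2c>2+c$.
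\end{proof}

\subsection{A quadratic identity and the coding}\label{cod}
For $k\ne0$ put $e_k=-\eta_k$. Let $\theta=\sum_{k\neq0} e_k$ and $\|d\|^2=\sum_{k\ne0}e_kd_k^2$. For a bounded sequence $x$ write
\[z_n=x_n-\zeta_0,\qquad d_n=x_n-\zeta_n,\qquad \Gamma_n=x_n^2-a-x_{n+1}-bx_{n-1}.\]
Then $\Gamma_k=d_k^2+(2\zeta_kd_k-d_{k+1}-bd_{k-1})-(a-a^*)$. Summing against $\eta$ removes the linear terms. Applied to $\sigma^nx$, this gives
\begin{equation}\label{master}
\sum_k\eta_k\Gamma_{n+k}=z_n^2-\|\sigma^nx-\zeta\|^2-(a-a^*)(1-\theta).
\end{equation}
For $a=a^*$ and the constant sequence $\zeta_0$, both the constant $\Gamma_n$ and the right-hand side are negative. Hence $\theta<1$, and summation against $\eta$ is an invertible operator on $\ell^\infty$. So for $a\ge a^*$ the bounded orbits are exactly the bounded solutions of
\begin{equation}\label{root}
x_n=\zeta_0+\omega_n\sqrt{\|\sigma^nx-\zeta\|^2+(a-a^*)(1-\theta)},\qquad\omega\in\Sigma.
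\end{equation}
The right-hand side is a $\sqrt\theta$-contraction of $\ell^\infty$, so each $\omega$ determines one orbit $x=\pi(\omega)$.

Fix $\vartheta\in(0,1)$ with $\theta_1^2:=\sum e_k\vartheta^{-2|k|}<1$. If $x'=\pi(\omega')$ and $\omega_n=\omega'_n$, then $|x_n-x_n'|\le\|\sigma^n(x-x')\|$. The weighted maximum principle gives
\begin{equation}\label{holder}
|x_n-x'_n|\le C\vartheta^{\dist(n,\{k:\,\omega_k\ne\omega'_k\})}.
\end{equation}
Thus $\pi$ is continuous and periodic orbits are dense in its image. Non-wandering points have bounded orbits \cite{DN}, so the image is $\Omega$.

Suppose no $z_n$ vanishes. Let $Z={\rm diag}(z_n)$. Define $H$, and matrices $E,A$ with zero diagonal, by
\[(Hv)_n=2x_nv_n-v_{n+1}-bv_{n-1},\qquad E_{n,n+k}=e_k,\qquad A_{n,n+k}=e_k(x_{n+k}-\zeta_k)/z_n.\]
The equation for $\eta$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{factor}
(I-E)H=2Z(I-A),\qquad\sum_k|A_{n,n+k}|\vartheta^{-|k|}\le\theta_1.
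\end{equation}
The first relation holds even if $x$ is not an orbit.

For $a>a^*$ the $z_n$ are bounded away from $0$. So $\pi$ is injective and $H^{-1}$ is uniformly bounded on $\ell^\infty$, which means that $\Omega$ is a hyperbolic horseshoe \cite[Theorem 7.6.5]{H}.

From now on $a=a^*$. Since $a>2+c$, both fixed points are saddles. Let $\lambda=e^\alpha$ and $\lambda_P=e^{\alpha_P}$ be the moduli of the unstable eigenvalues at $Q$ and $P$. Put
\[\beta=\alpha+\log(1/c)\ \text{ if }b>0,\qquad \beta=\alpha_P+\log(1/c)\ \text{ if }b<0.\]
By \eqref{holder}, $\zeta$ converges exponentially to $Q$ in the future, and to $Q$ ($b>0$) or $P$ ($b<0$) in the past. So $\eta$ is a decaying solution of a recurrence with exponentially convergent coefficients, and Levinson's theorem \cite{BL} gives
\[e_k\approx e^{-\alpha k},\qquad e_{-k}\approx e^{-\beta k}\qquad(k\ge1).\]
The sequence $(b^k\eta_k)$ solves $Hv=0$ along $\zeta$ and tends to $0$ at both ends. Hence $\zeta$ is an orbit of tangency, and $a^*$ is the first bifurcation parameter.

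If $z_n=0$ then $\sigma^nx=\zeta$. So $\pi$ is injective off a countable set without periodic points. We identify $\mathcal M(f)$ with the invariant measures on $\Sigma$, and this preserves entropy. Finally, summation over $k>0$ only gives
\begin{equation}\label{X}
z_0^2=X^++X^-,\qquad X^\pm:=\sum_{\pm k>0}e_kd_k^2,\qquad X^+=d_1-bg_1z_0.
\end{equation}

\subsection{Approaches to the tangency}\label{near}
Let $\ell^\pm(\omega)=\inf\{k\ge1\colon\omega_{\pm k}\ne\omega^*_{\pm k}\}$. The \emph{window} of a site $n$ is $W_n=[n-\ell^-(\sigma^n\omega),n+\ell^+(\sigma^n\omega)]$. By the form of $\omega^*$, each site lies in at most five windows.

\begin{lemma}\label{window}
We have $z_0^2\approx e^{-\alpha\ell^+}+e^{-\beta\ell^-}$. If $\omega'=\omega$ on the $m$-neighborhood of $W_0$, then $\|x-x'\|\le C\vartheta^m|z_0|$.
\end{lemma}
\begin{proof}
If $\omega_k\neq\omega^*_k$, then $\zeta_0$ separates $x_k$ from $\zeta_k$, so $|d_k|\ge c/2$. This gives the lower bound for $z_0^2$.

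Take finite $L^\pm\le\ell^\pm$, suppose $\omega'=\omega$ on $(-L^--m,L^++m)$, and put $\delta=x-x'$. It suffices to prove
\[\|\delta\|\le CS,\qquad S=\vartheta^m(e^{-\alpha L^+}+e^{-\beta L^-})^{1/2},\]
since the case $x'=\zeta$, $m=0$ gives the upper bound for $z_0^2$. By \eqref{holder}, $|\delta_k|\le C\vartheta^{m-\dist(k,[-L^-,L^+])}$. Outside $[-L^-,L^+]$ call this bound $v_k$.

On each of $[0,L^+]$ and $[-L^-,0]$, both orbits stay close to a fixed saddle except for boundedly many steps. The usual cone estimate gives $\varrho<1$, $\alpha'>\alpha/2$ and $\beta'>\beta/2$ such that
\[|\delta_k|\le C_1\varrho^{|k|}(|\delta_0|+|\delta_1|)+v_k.\]
Here $v_k=C\vartheta^me^{-\alpha'(L^+-k)}$ on $(0,L^+]$ and $v_k=C\vartheta^me^{-\beta'(L^-+k)}$ on $[-L^-,0]$. Summing geometric series gives $\|\sigma^nv\|\le C(n)S$.

Fix $N\geq1$ with $2C_1\varrho^N\le1$. If $\min L^\pm\le N$, the claim follows from \eqref{holder}. Otherwise let $M=\max_{|k|\le N}|\delta_k|$, attained at $n$. Then $|\delta_k|\le M+v_k$ for all $k$, so $M\le\|\sigma^n\delta\|\le\sqrt\theta M+CS$. Hence $M\le CS$ and $\|\delta\|\le CS$.
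\end{proof}

\section{Symbolic description of the potential}
In Sect.\ref{exp} we replace $\log J^u$ by an explicit function on $\Sigma$. In Sect.\ref{ind} we induce to make it H\"older continuous. In Sect.\ref{crit} we deduce a criterion for analyticity.

\subsection{Unstable Lyapunov exponents}\label{exp}
Off the orbit of tangency define
\[\Phi(\omega)=\log|2z_0|+R(\omega),\qquad R(\omega)=\sum_{j\ge1}\frac{(E^j)_{00}-(A^j)_{00}}j.\]
By \eqref{factor}, $R$ is bounded. Let $\Delta(\omega)=\min(\alpha\ell^+,\beta\ell^-)$ if $\min\ell^\pm\ge3$, and $\Delta(\omega)=0$ otherwise. Lemma \ref{window} gives $\Phi=-\Delta/2+O(1)$.

If $\Delta>0$, then $\ell^+-2$ is the length of the plus run starting at site $2$. If also $b<0$, then $\ell^--2$ is the length of the minus run ending at $-2$. In particular, $\Delta$ and $\Phi$ are integrable for every invariant measure.

\begin{prop}\label{formula}
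Each ergodic $\mu\in\mathcal M(f)$ has one positive and one negative Lyapunov exponent, and $\lambda^u(\mu)=\int\Phi\,d\mu$.
\end{prop}
\begin{proof}
Let $x=\pi(\omega)$ be typical. Changing $\omega_0$ gives an orbit $x'\ne x$ with $x_n-x_n'=O(\vartheta^{|n|})$. The difference solves $v_{n+1}+bv_{n-1}=(x_n+x'_n)v_n$, an exponentially small perturbation of $Hv=0$. Such perturbations do not change Lyapunov exponents \cite[Theorem 4.1]{R}. This proves the first assertion.

By integrability, $|z_n|\ge\kappa(\omega)\vartheta^{|n|/2}$ for a measurable $\kappa>0$. By Lusin's theorem and recurrence, there are $N\to\infty$ along which $\sigma^N\omega\to\omega$, and along which $\kappa$ and the Oseledets splitting converge to their values at $\omega$. Let $\tilde x$ be the periodic extension of $(x_0,\dots,x_{N-1})$, with matrices $\tilde H,\tilde A$.

For $0\le n<N$, the $n$-th rows of $\tilde A$ and $A$ differ by $o(1)\vartheta^{\min(n,N-n)/2}$ in the weighted norm of \eqref{factor}. Take determinants in \eqref{factor} on the space of $N$-periodic sequences, and expand $\log\det(I-\tilde A)$ and $\log\det(I-E)$ in traces. This gives
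\[\log|\det\tilde H|=\sum_{n=0}^{N-1}\Phi(\sigma^n\omega)+O(1).\]
On the other hand $\det\tilde H={\rm tr}\,Df^N(x_0,x_{-1})-1-b^N$. Since the splittings converge, its modulus is $e^{N\lambda^u(\mu)+o(N)}$.
\end{proof}

For two sequences put $\varepsilon_n=\|(\sigma^nx-\zeta)/z_n-(\sigma^nx'-\zeta)/z'_n\|\le2$. Telescoping $A^j-A'^j$ and using \eqref{factor}, we get
\begin{equation}\label{Rvar}
|R(\omega)-R(\omega')|\le C\sum_n\vartheta^{|n|}\varepsilon_n.
\end{equation}
If $\omega'=\omega$ on the $m$-neighborhood of $W_n$, Lemma \ref{window} gives
\begin{equation}\label{zvar}
\varepsilon_n+|\log(z_n/z'_n)|\le C\vartheta^m.
\end{equation}
Comparison with the constant sequences shows that, inside a run, $\Phi$ approaches $\alpha$ or $\alpha_P$ exponentially fast in the distance to the ends of the run. So on a segment with $N_\pm$ signs $\pm$ and $J$ runs,
\begin{equation}\label{sum}
\sum\Phi=\alpha N_++\alpha_PN_--\tfrac12\sum\Delta+O(J).
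\end{equation}

Define
\[\chi=\frac\alpha2\ \text{ if }b>0,\qquad\chi=\frac{\alpha(\beta+2\alpha_P)}{2(\alpha+\beta)}\ \text{ if }b<0,\qquad P_\infty(t)=\max(-t\alpha,-t\alpha_P,-t\chi).\]
Suppose the runs associated above with the sites where $\Delta>0$ lie in the segment. Then $\sum\Delta\le\alpha N_++O(J)$, and for $b<0$ also $\sum\Delta\le\beta N_-+O(J)$. The extreme cases are $N_+=0$, $N_-=0$ and, for $b<0$, $\alpha N_+=\beta N_-$. Hence
\begin{equation}\label{infty}
-t\sum\Phi\le(N_++N_-)P_\infty(t)+C|t|J.
\end{equation}
Write $[+-]=\{\omega_{-1}=+,\ \omega_0=-\}$. By \eqref{infty}, $F_t(\mu)\le P_\infty(t)+o(1)$ as $\mu[+-]\to0$, locally uniformly in $t$.

The idea of the next proof is due to Makarov \& Smirnov \cite{MS}, and was adapted to tangencies in \cite{L,T1,T2}.

\begin{lemma}\label{gap}
For all $t$, $P(t)>\max(-t\alpha,-t\alpha_P)$. If $0<b<1$, then also $P(t)>-t\alpha/2$. If $b=1$, there are periodic orbits with exponents tending to $\alpha/2$.
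\end{lemma}
\begin{proof}
Concatenate words ${+}^n{-}{-}$, with $n$ independent and uniform in $[N,N+\sqrt N]$. The resulting measure has entropy at least $(\log N)/(5N)$. By \eqref{sum} its exponent is $\alpha+O(1/N)$. So $F_t>-t\alpha$ for large $N$. The words ${-}^n{+}{+}$ give the same for $\alpha_P$.

For $0<b<1$ use ${+}^n{-}{+}{-}$. Since $\beta>\alpha$, we have $\Delta=\alpha\ell^+$ at each isolated plus, and the exponent is $\alpha/2+O(1/N)$. For $b=1$ use this word with a constant $n$.
\end{proof}

\subsection{Inducing}\label{ind}
Fix $K\ge6$. A site $n$ is \emph{deep} if $\min\ell^\pm(\sigma^n\omega)>K$. Deep sites are at least $K$ apart. Let
\[B_K=\{\omega\in[+-]\colon\text{none of the sites $-1,0,1$ is deep}\},\]
and let $\tau$ be the first return time to $B_K$. Take the words $\omega_{[-K-1,K+1]}$, $\omega\in B_K$, as vertices, and the words $\omega_{[-K-1,\tau+K+1]}$ as edges. This graph has finitely many vertices, is strongly connected, and has a loop given by the alternating sequence. The first return map is the shift on its bi-infinite paths. Put
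\[\Psi=\sum_{n=0}^{\tau-1}(\Phi\circ\sigma^n-\alpha/2).\]
Call a function \emph{H\"older} if its values on paths that agree on $[-j,j]$ differ by at most $C\varrho^j$ for all $j\ge0$, with some $\varrho<1$.

\begin{lemma}\label{induced}
$\Psi$ is H\"older.
\end{lemma}
\begin{proof}
Let $\tau_i$ be the successive return times, $\tau_0=0$. The window of a deep site in $[\tau_i,\tau_{i+1})$ lies in $[\tau_i-1,\tau_{i+1}]$, because the pairs ${+}{-}$ at the two returns stop it. At other sites $|z_n|\ge1/C_K$. There we replace $W_n$ by $[n-K,n+K]$, and \eqref{zvar} holds with a constant $C_K$ by \eqref{holder}. The modified windows still have bounded overlap.

If two paths agree on $[-j,j]$, the sequences agree on $V=[\tau_{-j}-K-1,\tau_{j+1}+K+1]$. For $\tau_{-j}\le n<\tau_{j+1}$ we have $W_n\subset V$ and
\[\dist(n,[0,\tau))+\dist(W_n,\mathbb Z\setminus V)\ge j.\]
For other $n$ the first term alone is at least $j$. By bounded overlap, the sum of $\vartheta^{\dist(W_n,\mathbb Z\setminus V)/2}$ over the former $n$ is at most $C_K$. Summing \eqref{Rvar} and \eqref{zvar} over $[0,\tau)$ therefore gives the bound $C_K\vartheta^{j/2}$.
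\end{proof}

We quote the following from \cite[Chapter 2]{MU} and \cite{S}. See \cite[Sect.3]{MiU} for the two-sided version.

\begin{prop}\label{gibbs}
On the paths of such a graph, a H\"older function $\phi$ is cohomologous, by a bounded function, to a H\"older function of the future. Suppose $\phi$ is \emph{summable}, that is, $\sum_e\exp\sup_{[e]}\phi<\infty$. Then:
\begin{itemize}
\item its pressure is finite, and is the supremum of $h(\nu)+\int\phi\,d\nu$ over invariant $\nu$ with $\phi\in L^1(\nu)$;
\item it has an ergodic Gibbs measure of full support, with $\nu[e]\approx\exp\sup_{[e]}\phi$. If $\phi$ is integrable for this measure, it is the only maximizer;
\item the transfer operator on bounded H\"older functions has a simple leading eigenvalue, the exponential of the pressure, and a spectral gap.
\end{itemize}
In a finite-dimensional linear family, the pressure is analytic in the interior of the set of summability, and its first derivatives are integrals against the Gibbs measure.
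\end{prop}

Let $\mathcal P(t,s)$ be the pressure of $-t\Psi-s\tau$, and put $s(t)=P(t)+t\alpha/2$. Ergodic measures $\mu$ with $\mu(B_K)>0$ correspond to ergodic induced measures $\nu$ with $\int\tau d\nu<\infty$. By the formulas of Abramov and Kac,
\begin{equation}\label{kac}
h(\nu)-\int(t\Psi+s\tau)d\nu=\big(F_t(\mu)+t\alpha/2-s\big)/\mu(B_K).
\end{equation}

\subsection{A criterion}\label{crit}
\begin{prop}\label{criterion}
If $P(t_*)>P_\infty(t_*)$, then for $t$ near $t_*$ the pressure is analytic and there is a unique equilibrium measure, which has full support.
\end{prop}
\begin{proof}
Take $\varepsilon>0$ with $P(t)>P_\infty(t)+3\varepsilon$ near $t_*$. Each pair ${+}{-}$ that is not a return lies next to a deep site. So $\mu(B_K)=0$ implies $\mu[+-]\le3/K$, and hence $F_t(\mu)\le P_\infty(t)+\varepsilon$ if $K$ is large.

For the same reason a first return word has at most $6\tau/K+14$ runs. So for large $K$ at most $C_Ke^{\varepsilon n/2}$ edges have $\tau=n$. Inequality \eqref{infty} applies to the word, except at the sites $0,1,\tau-1$, where $\Delta\le C_K$. Thus $-t\Psi-s\tau$ is summable for $s>s(t)-2\varepsilon$, and $\tau$ has exponential tails for its Gibbs measure.

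By \eqref{kac}, $\mathcal P(t,s)>0$ for $s<s(t)$ and $\mathcal P(t,s(t))\le0$. Hence $\mathcal P(t,s(t))=0$. Proposition \ref{gibbs} and the ergodic decomposition give existence, uniqueness and full support. Since $\partial_s\mathcal P=-\int\tau d\nu<0$, the function $s(t)$ is analytic.
\end{proof}

\section{The area-preserving map}
Throughout this section $b=1$. We bound orbits in Sect.\ref{apr} and determinants of runs in Sect.\ref{runs}. In Sect.\ref{piv} we treat the sites where $x_n$ may be small. The next proposition is then proved in Sect.\ref{pf}.

A deep site is the center of a word ${+}^{K-1}{-}{\pm}{-}{+}^{K-1}$. So every first return word has the form
\begin{equation}\label{chain}
{-}^k\,{+}^{n_0}({-}{\pm}{-}){+}^{n_1}\cdots({-}{\pm}{-}){+}^{n_r},\qquad r\ge0,
\end{equation}
with all $n_i\ge K-1$ if $r\geq1$.

\begin{prop}\label{key}
We have $\alpha_P>\alpha/2$, and there is $\kappa>0$ such that:
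\begin{itemize}
\item[(a)] $\lambda^u(\mu)\ge\alpha/2+\kappa\mu[+-]$ for all $\mu\in\mathcal M(f)$;
\item[(b)] if $K$ is large, then on the word \eqref{chain}
\[\Psi\ge\kappa k+\frac\alpha4(n_0+n_r)+\sum_{i=1}^r\log\left(2.4\sqrt{\cosh\tfrac\alpha2(n_i-n_{i-1})}\right)-C_K;\]
\item[(c)] some $\mu$, which charges every $B_K$, satisfies $h(\mu)>2.2(\lambda^u(\mu)-\alpha/2)$.
\end{itemize}
\end{prop}

\subsection{Bounds on orbits}\label{apr}
The map defined by \eqref{system} preserves the set where $u_{-n}=u_n$, $\gamma_{-n}=\gamma_n$, $a\in[5.698,5.701]$ and
\[\begin{array}{c|cccc}
n&1&2&3&\ge4\\\hline
u_n&[2.8346,2.8359]&[2.508,2.511]&[3.43,3.436]&[3.56,3.589]\\
\gamma_n&[0.1701,0.1703]&[0.205,0.2055]&[0.1485,0.149]&[0.1421,0.1434]
\end{array}\]
We take the fixed point in this set, and write $\rho=\gamma_1=-\zeta_0$. Then
\[3.588\le q\le3.589,\quad1.588\le|p|\le1.5887,\quad7.0339\le\lambda\le7.0352,\quad\lambda_P^4\ge1.28\lambda^2.\]
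In particular $\alpha_P>\alpha/2$. Every bounded orbit has $|x_n|\le q$, so $\gamma_k\ge1/\lambda$ for $k\ge2$. Hence
\begin{equation}\label{ek}
e_k\ge1.8\lambda^{-k},\quad e_{k-1}\le\lambda e_k\quad(k\ge4),\qquad\sum_{k>0}e_k\le0.212.
\end{equation}
By \eqref{X} and symmetry,
\begin{equation}\label{X1}
X^\pm=x_{\pm1}+u_1+\rho(x_0+\rho)\ge0.
\end{equation}
Recall that $x_n\ge-\rho$ at plus sites and $x_n\le-\rho$ at minus sites. We consider sequences whose runs are all finite, and call a plus run \emph{long} if its length is at least $2$.

\begin{lemma}\label{bounds}
\begin{itemize}
\item[(a)] A minus site next to a plus has $|x|\ge1.64$. Next to a long run it has $|x|\ge2.23$.
\item[(b)] An isolated plus has $x\le1.28$. The center of a minus run of length $3$ has $|x|\le1.32$. On a long run $x\ge2.12$, and $x\ge2.352$ if its length is at least $3$.
\item[(c)] On a minus run of length at least $4$ we have $|x|\ge1.05$, and $|x|\le2.687$ at the ends. If it lies between isolated pluses, these numbers improve to $1.2$ and $2.436$.
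\end{itemize}
\end{lemma}
\begin{proof}
We use $x_n^2=a+x_{n-1}+x_{n+1}$. By \eqref{X1}, a neighbor of a minus site of value $-u$ is at least $-(2.865-0.17u)$, and at least $-2.836$. So a minus next to a plus of value $x$ has modulus at least $\sqrt{2.862+x}\ge1.64$.

An isolated plus therefore has $x^2\le a-2\sqrt{2.862+x}$, so $x\le1.28$. Any plus next to a minus has $x^2\le a+q-\sqrt{2.862+x}$, so $x\le2.64$. Hence minus sites have $|x|\le3.314$. The minimum $m$ over a long run satisfies $m^2\ge2.384+m$, so $m\ge2.12$. Its interior sites are then $\ge3.152$, and if there are any, its ends are $\ge2.352$.

In a minus run of length $3$, the center has modulus at most $\sqrt{a-3.28}\le1.556$. So the ends have modulus at least $1.99$, and the center at most $1.32$. This proves (a) and (b).

For (c), let $m$ be the least modulus at an interior site, and suppose $m\le1.2$. All interior moduli are at most $\sqrt{a-2m}$, and those at the ends are at most $U=2.865-0.17m$. The minimizing site has an interior neighbor, so $m^2+\sqrt{a-2m}+U\ge a$. The left side is convex in $m$ and is less than $a$ at $0$ and $1.05$. Hence $m>1.05$. An end next to an isolated plus then has modulus at most $\sqrt{a+1.28-1.05}\le2.436$. With $U=2.436$ the same argument gives $m>1.2$.
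\end{proof}

\subsection{Determinants of runs}\label{runs}
For an interval $I$, let $D(I)$ be the modulus of the determinant of $H$ restricted to $I$. Up to sign, the entries of $Df^N$ are such determinants.

\begin{lemma}\label{det}
A long run of length $n$ has $D\ge0.34\lambda^n$. It has $D\ge0.409\lambda^n$ if $n\ge3$ and both ends are $\ge2.507$. A minus run of length $k=2$ or $k\ge4$ has $D\ge\max(0.59\lambda_P^k,\,0.755\lambda^{k/2})$. It has $D\ge1.28\lambda^{k/2}$ if it lies between isolated pluses.
\end{lemma}
\begin{proof}
For length $2$ use $D=4x_1x_2-1$. In general, if $|x_j|\ge1$ on a run, then
\[\log D\ge\sum_j\psi(|x_j|),\qquad\psi=\operatorname{arcosh}.\]
To see this, factor out the diagonal and expand the logarithm over closed walks. By the arithmetic--geometric mean inequality, a walk of length $l$ has weight at most the average of $|2x_j|^{-l}$ along it. Now use $\sum_{l\ \rm even}\binom l{l/2}(2u)^{-l}/l=\log2u-\psi(u)$.

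Inside a plus run, $y_j=q-x_j$ satisfies $(q+x_j)y_j=y_{j-1}+y_{j+1}$ with $q+x_j\ge6.74$. By the maximum principle, the interior $y_j$ sum to at most $0.179(y_1+y_n)$. Also $\psi'\le0.335$ on $[3.15,q]$, and $\psi(q)=\alpha$. If both ends are at least $m$, then
\[\log(D/\lambda^n)\ge2\big(\psi(m)-\alpha-0.06(q-m)\big).\]
Take $m=2.352$ and $m=2.507$.

Inside a minus run, $v_j=|x_j|-|p|$ satisfies $(|x_j|+|p|)v_j=-v_{j-1}-v_{j+1}$, and $v_1,v_k>0$. Let $m$ be the lower bound in Lemma \ref{bounds}(c), and define $\varrho<1$ by $\varrho+1/\varrho=m+|p|$. The contribution of $v_1$ to $v_j$ has sign $(-1)^{j-1}$ and modulus at most $\varrho^{j-1}v_1$, and likewise for $v_k$. So the negative parts of the $v_j$ sum to at most $(v_1+v_k)\varrho/(1-\varrho^2)$. Bounding the concave function $\psi$ by its chord on $[m,|p|]$ gives
\[\log(D/\lambda_P^k)\ge\sum_{j=1,k}\big(\psi(|p|+v_j)-\psi(|p|)-Sv_j\big),\qquad S=\frac{\psi(|p|)-\psi(m)}{(|p|-m)\sqrt{(m+|p|)^2-4}}.\]
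Each summand is concave in $v_j$ and vanishes at $0$. For $m=1.05$ we have $S\le0.781$, and the summand is $\ge-0.26$ up to $|x_j|=2.687$. For $m=1.2$ we have $S\le0.551$, and it is $\ge0$ up to $|x_j|=2.436$. Finally use $\lambda_P^4\ge1.28\lambda^2$.
\end{proof}

\subsection{Pivots}\label{piv}
A \emph{pivot} is an isolated plus or the center of a minus run of length $3$. A \emph{block} is the interval strictly between consecutive pivots, and its \emph{pieces} are its maximal subintervals of constant sign.

On a block $|x_j|\ge1$. So the ratios $J_j=2x_j-1/J_{j-1}$ of successive minors have the sign of $x_j$, and a change of sign only increases their moduli. Thus $D$ of a block is at least the product of $D$ over its pieces.

Eliminating the blocks leaves a tridiagonal matrix indexed by the pivots. Its off-diagonal entries have moduli $1/D(I)$. For a pivot placed at $0$, the diagonal entry is $\Pi=2x_0-G_1-G_{-1}$. Here $G_k=(2x_k-G_{k'})^{-1}$, and $G=0$ at the adjacent pivots. Since $G_{\pm1}<0$, \eqref{X} gives
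\begin{equation}\label{half}
\omega_0\Pi=2|z_0|+\omega_0(|G_1|+|G_{-1}|-2\rho)\ge w^++w^-,\qquad w^\pm=\sqrt{2X^\pm}+\omega_0(|G_{\pm1}|-\rho).
\end{equation}
We attach $w^+$ to the block on the right of the pivot and $w^-$ to the block on its left.

\begin{lemma}\label{block}
The two numbers $w,w'$ attached to a block $I$ are positive, and
\[Y(I):=2D(I)\sqrt{ww'}\ge1.09\,\lambda^{(|I|+1)/2}.\]
If $|I|>1$, there is an extra factor $1.03$ on the right for each minus piece of $I$.
\end{lemma}
\begin{proof}
\emph{Case I: $I=\{1\}$.} Put $u=|x_1|=\sqrt{a+x_0+x_2}$. The quantities \eqref{X1} facing $I$ are
\[X=u_1-u+\rho z_0,\qquad X'=u_1-u+\rho z_2.\]
Both decrease in $x_0$ and in $x_2$, because $1/(2u)>\rho$. It suffices to show $u^2ww'\ge3.68$. The two pivots cannot both be minus, so we may assume $\omega_2=+$ and $x_0\le x_2$.

Suppose $\omega_0=+$. If $x_2>1.1$, then $u\ge2.574$ and $|x_3|\ge1.99$, so $x_2^2<1.14$, which is absurd. Hence $x_2\le1.1$, $2.314\le u\le2.811$, $X\ge0.2395$ and $w\ge0.692$. Since $x_2\ge(u^2-a)/2$,
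\[X'\ge2.3789-u+0.085u^2\ge1.8043-0.558u.\]
The function $u^4(1.8043-0.558u)$ is log-concave and exceeds $14.7$ at both endpoints. So $u^2ww'\ge0.692\sqrt{29.4}>3.68$.

Suppose $\omega_0=-$. By Lemma \ref{bounds}, $X'\ge X\ge0.2247$. So $|z_0|,z_2\ge0.474$ by \eqref{X}. This improves the bounds to $2.16\le u\le2.52$, $X\ge0.236$ and $X'\ge2.915-u$. With $\varepsilon=1/(2u)-\rho\in[0,0.062]$ we get
\[u^2ww'=u^2(\sqrt{2X}-\varepsilon)(\sqrt{2X'}+\varepsilon)\ge0.625\,u^2\big(\sqrt{5.83-2u}+0.062\big).\]
The right side is log-concave and exceeds $3.75$ at both endpoints.

\emph{Case II: $|I|>1$.} Place the left pivot at $0$, and put $\phi=(2w/(1.09\sqrt\lambda))^{1/2}$. The right end is symmetric.

Suppose $I$ begins with ${-}{-}$. Then the pivot is a plus and $|x_1|\le\sqrt{a+x_0-1.05}$. By \eqref{X1}, $X^+\ge0.645$. Also $|G_1|\ge0.205$. So $w\ge1.17$ and $\phi\ge0.899$.

Otherwise $I$ begins with ${-}{+}^n{-}$, $n\ge2$. Then $x_1^2\ge a-1.32+2.12$, so $2|x_1|\ge5.09$ and $|G_1|\le1/5.09$. Let $\ell=n+2$. We have $|d_\ell|\ge2.23+3.56$, so $X^+\ge1.2\lambda^{-n}$ by \eqref{ek}. Iterate
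\[G_k-g_k=G_kg_k(-2d_k+G_{k+1}-g_{k+1})\]
for $1\le k<\ell$. Use $|G_k|\le1$, $e_{\ell-1}|G_\ell-g_\ell|\le1.15\lambda e_\ell\le2e_\ell|d_\ell|$, and the Cauchy--Schwarz inequality. The result is
\begin{equation}\label{G}
|G_1-g_1|\le2|G_1|\sum_{k=1}^\ell e_k|d_k|\le0.921|G_1|\sqrt{X^+}.
\end{equation}
So $w\ge1.23\sqrt{X^+}$ and $\phi\ge0.965\lambda^{-n/4}$.

Now $Y(I)/(1.09\lambda^{(|I|+1)/2})$ is at least the product of the two numbers $\phi$ and of $D(J)\lambda^{-|J|/2}$ over the pieces $J$. By Lemma \ref{det}, a long run of length $n$ can give a factor $0.583\lambda^{n/4}\ge1.546$ to each adjacent minus piece. Give each $\phi$ to the minus piece at its end of $I$. A minus piece then has total at least
\[\begin{array}{ll}
0.965\cdot0.583\cdot5.09/\sqrt\lambda&\text{for one site next to a pivot,}\\
1.546^2\cdot5.09/\sqrt\lambda&\text{for one site between long runs,}\\
0.899^2\cdot1.28&\text{for a longer piece between pivots,}\\
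0.899\cdot1.546\cdot0.755&\text{for any other piece.}
\end{array}\]
All four numbers exceed $1.03$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}\label{pf}
(a) Let $\mu\ne\delta_P,\delta_Q$ be ergodic, and take a long interval between two pivots of a typical sequence. The reduced determinant is $\prod j_i\Pi_i$. Here $j_1=1$ and $j_{i+1}=1-\epsilon_i/j_i$, where for the block $I$ between the two pivots
\[|\epsilon_i|=\frac1{D(I)^2|\Pi_i\Pi_{i+1}|}\le\frac4{Y(I)^2}\le0.0681.\]
So $j_i\ge0.926$. By \eqref{half}, $|\Pi|\ge2\sqrt{w^+w^-}$. Hence the full determinant has modulus at least $C^{-1}\prod_I0.926\,Y(I)$. Since $0.926\cdot1.09>1.009$, (a) holds with $\kappa=\log1.009$. If pivots almost surely do not occur, the product over pieces in Case II applies directly.

(b) Complete the edge to a closed path by a path from a fixed finite list. By Lemma \ref{induced} and Proposition \ref{formula}, it suffices to bound the growth of determinants along the resulting periodic orbit. We repeat (a) with better constants.

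As $K\to\infty$, the orbit around a deep site tends to $\zeta$. So for large $K$ the two adjacent minus sites have $2|x|\ge5.66$ and $|G_{\pm1}|\le0.171$. By \eqref{half} and \eqref{G}, $|\Pi|\ge1.77|z_0|$ at a deep site. A plus run of length $n$ between two deep sites has $D\ge0.409\lambda^n$. Using the sites $\ell-1,\dots,\ell+2$, the quantities $X^\pm$ facing this run are at least
\[1.8\lambda^{-n-2}\left[\lambda(q-u_2)^2+(q+u_1)^2+\frac{(q+\rho)^2}\lambda+\frac{(q+u_1)^2}{\lambda^2}-o(1)\right]\ge1.89\lambda^{-n}.\]
For such blocks $\epsilon_i=O(\lambda^{-n})$, so $j_{i+1}=1-o(1)$.

Only boundedly many other pieces and pivots occur in a period. They are covered by the earlier bounds at the cost of a factor $C_K$. Since $\lambda^{-n}+\lambda^{-n'}=2\lambda^{-(n+n')/2}\cosh\frac\alpha2(n-n')$, we obtain (b) from
\[5.66^2\cdot0.409\cdot1.77\sqrt{2\cdot1.89}\;\lambda^{-3/2}>2.41.\]

(c) Put minus signs at the even sites and fair independent signs at the odd sites, and average over the shift. The entropy is $\frac12\log2$. Let $y$ be the value at an odd site and $u,u'\ge1$ the moduli of its neighbors. Eliminating the even sites and applying Hadamard's inequality gives
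\[2\lambda^u\le\mathbb E\log2u+\tfrac12\mathbb E\log\left[\Big(2y+\frac1{2u}+\frac1{2u'}\Big)^2+\frac1{4u^2}+\frac1{4u'^2}\right].\]
The orbit equation and stationarity give $\mathbb Ey^2=a-2\mathbb Eu$ and $\mathbb E[y/u+y/u']=\mathbb E[u-a/u]$. So the bracket has mean at most $\mathbb E[4a-6u-2a/u+1.5/u^2]$. This integrand is concave for $u\ge1$. With $v=\mathbb Eu\ge1$, Jensen's inequality gives
\[e^{4\lambda^u}\le16av^2-24v^3-8av+6<92.\]
Hence $\lambda^u-\alpha/2<\frac14\log(92/49.47)<0.156$, and $2.2\cdot0.156<\frac12\log2$. \qed

\section{Proofs of the theorems}
We prove Theorem A(a)--(c) in Sect.\ref{freeze}, Theorem A(d) in Sect.\ref{sing}, and Theorem B in Sect.\ref{other}.

\subsection{The phase transition}\label{freeze}
Let $b=1$ and let $K$ be large. We have
\[2\sum_{j\in\mathbb Z}\frac1{\cosh(\alpha j/2)}<6.45<2.4^{2.2}.\]
Sum over $r$, the signs and the differences $n_i-n_{i-1}$ in Proposition \ref{key}(b). This shows that $-t\Psi$ is summable for $t\ge2.2$. The same inequality bounds $k$, $r$ and $\max n_i$ linearly in $\Psi$. So $\Psi$ is bounded below and
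\begin{equation}\label{tau}
\tau\le C_K(1+\Psi^2).
\end{equation}
Hence $\tau$ and $\Psi$ are integrable for the Gibbs measure of $-t\Psi-s\tau$ whenever $t>2.2$ and $s\ge0$.

By Proposition \ref{key}(a) and Kac's formula, $\partial_t\mathcal P(t,0)\le-\kappa$. By Proposition \ref{key}(c) and \eqref{kac}, $\mathcal P(t,0)>0$ for $t$ slightly above $2.2$. So $\mathcal P(\cdot,0)$ has a unique zero $t_c>2.2$. By \eqref{kac}, every ergodic $\mu$ charging $B_K$ satisfies
\begin{equation}\label{ratio}
h(\mu)\le t_c\big(\lambda^u(\mu)-\alpha/2\big),
\end{equation}
with equality for exactly one measure $\mu_{t_c}$. This measure has full support, so it charges every $B_{K'}$. Therefore $t_c$ and $\mu_{t_c}$ do not depend on $K$.

Every ergodic measure other than $\delta_P,\delta_Q$ charges $B_K$ for large $K$. For these two, \eqref{ratio} is strict. So \eqref{ratio} holds on all of $\mathcal M(f)$, with equality only at $\mu_{t_c}$. Moreover $\lambda^u>\alpha/2$ on $\mathcal M(f)$, while $\inf\lambda^u=\alpha/2$ by Lemma \ref{gap}. This proves (b), and (a) for $t=t_c$.

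For $t<t_c$ we have $P(t)\ge F_t(\mu_{t_c})>-t\alpha/2$. With Lemma \ref{gap} this gives $P(t)>P_\infty(t)$. Proposition \ref{criterion} now gives the rest of (a), and the analyticity in (c).

Fix $K$. Since $\mu_t$ charges $B_K$, \eqref{kac} gives $\mathcal P(t,s(t))=0$ for $2.2<t\le t_c$. Replace $\Psi$ by its one-sided version, and let $\mathcal L_{t,s}$ be the transfer operator of $-t\Psi-s\tau$. By \eqref{tau} it is $C^\infty$ in operator norm on $\{{\rm Re}\,t>2.2,\ {\rm Re}\,s\ge0\}$, and holomorphic in the interior. By the spectral gap, the same holds for $\mathcal P$ near $(t_c,0)$.

So $\mathcal P(t,s)=0$ has a $C^\infty$ solution $t=T(s)$ for small $s\ge0$. Its derivative is $T'(0)=-1/(\lambda^u(\mu_{t_c})-\alpha/2)$, and its inverse is $s(t)$. This proves (c).

\subsection{The essential singularity}\label{sing}
We use that \eqref{tau} is sharp. In \eqref{chain} start with a single minus, and let the $n_i$ rise from $K$ to $K+k$ and fall back in steps of $1$. By \eqref{sum} we obtain, for each $k$, an edge $\mathbf e_k$ with
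\[\tau\ge k^2,\qquad\Psi\le Ck.\]

Suppose that (d) is false. Then $T$ extends holomorphically near $0$. By the identity theorem, $\mathcal L=\mathcal L_{T(s),s}$ has leading eigenvalue $1$ on a small half-disc $\mathbb D=\{|s|\le\varepsilon,\ {\rm Re}\,s\ge0\}$. Uniformly on $\mathbb D$ we have $\mathcal L^m=\phi\otimes\nu+O(\varrho^m)$ with $\nu(\phi)=1$ and $\varrho<1$.

For each path $w$ of length $m$ choose a point $\xi_w\in[w]$, and put
\[\mathcal Z_m(s)=\sum_w(\mathcal L^{2m}1_{[w]})(\xi_w)=\sum_ve^{-T(s)\Psi_v-s\tau_v}.\]
Here $v$ runs over closed paths of length $2m$, and $\Psi_v,\tau_v$ are Birkhoff sums along them.

The H\"older norms of $\mathcal L^m1_{[w]}$ sum to $O(e^{\varepsilon'm})$, where $\varepsilon'\to0$ with $\varepsilon$. Multiplying $1_{[w]}$ by $\phi-\phi(\xi_w)$ gains an exponentially small factor in this bound. So, up to errors exponentially small in $m$, $\mathcal Z_m$ equals $\sum_w\phi(\xi_w)\nu(\mathcal L^m1_{[w]})$, and hence equals $\nu(\mathcal L^m\phi)=1$. Since $-2.2\Psi$ is summable, the terms with $\Psi_v>C_1m$ contribute $O(e^{-m})$ if $C_1$ is large. Thus for some $\varrho_1<1$,
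\begin{equation}\label{trace}
\sum_{\Psi_v\le C_1m}e^{-T(s)\Psi_v-s\tau_v}=1+O(\varrho_1^m)\quad\text{on }\mathbb D.
\end{equation}
In this sum $|\Psi_v|\le Cm$, and $\tau_v\le Cm^2$ by \eqref{tau}.

Take $m=\lfloor k^{1.2}\rfloor$, $M=k^{1.8}$ and $s_0=k^{-3}$. Multiply \eqref{trace} by $e^{-sM}$ and apply $(-d/ds)^k$ at $s_0$. By Cauchy's estimate, the right side becomes at most
\[M^k+Ck!\,k^{3k}\varrho_1^m\le2k^{1.8k}.\]

On the left put $s=s_0-u$. Each term is $(1+o(1))e^{-t_c\Psi_v}e^{yu}g(u)$, where the first factor does not depend on $u$, and
\[y=\tau_v+M+T'(s_0)\Psi_v\ge\tau_v+M/2,\qquad g(u)=e^{-\Psi_v(T(s_0-u)-T(s_0)+T'(s_0)u)}.\]
Write $g(u)=1+\sum_{j\ge2}\hat g_ju^j$. The $k$-th derivative of $e^{yu}g(u)$ at $0$ differs from $y^k$ by at most
\[y^k\sum_{j\ge2}|\hat g_j|(k/y)^j\le y^k\big(e^{Cmk^2/M^2}-1\big)=o(y^k).\]
So all terms on the left become positive.

Keep only the paths that begin with $\mathbf e_k$. They have $y\ge k^2$. By $\mathcal P(t_c,0)=0$ and the Gibbs property, their weights $e^{-t_c\Psi_v}$ sum to at least $e^{-Ck}-O(e^{-m})$. We conclude that $e^{-Ck}k^{2k}\le2k^{1.8k}$ for large $k$, which is false. This completes the proof of Theorem A. \qed

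\subsection{Proof of Theorem B}\label{other}
By Proposition \ref{criterion} it suffices to show $P(t)>P_\infty(t)$ for all $t$. Since $\chi\le\max(\alpha,\alpha_P)$, Lemma \ref{gap} gives this for $t\le0$. It also gives it for all $t$ when $0<b<1$. When $-1\le b<0$, the Appendix provides a periodic orbit with exponent less than $\chi$. So $P(t)>-t\chi$ for $t>0$, and Lemma \ref{gap} covers the other two terms of $P_\infty$. \qed

\section*{Appendix: a periodic orbit with small exponent}
Let $b=-c\in[-1,0)$. We find a periodic orbit with exponent less than $\chi$. Its period is $3$ if $c\ge0.01$, and is about $\log_4(1/c)$ otherwise. We write $M$ for the modulus of its unstable multiplier.

\subsection*{Step 1: period three}
Substitute $x_j=s/3+2{\rm Re}(\xi e^{2\pi ij/3})$ in the orbit equation. The orbits of period $3$ correspond to the roots $s$ of the first equation below, and their traces are given by the second:
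\begin{gather*}
s(s+1-c)=a-2-2c-2c^2,\\
-{\rm tr}\,Df^3=8(1-c^3)+8s(s+1-c)^2+s(16+22c+16c^2).
\end{gather*}
Take the larger root, so that $s\ge-(1-c)/2$. The last expression increases on this range, starting from $c^3-1$.

A real H\'enon map of entropy $\log2$ has $M>2^n$ on every orbit of period $n$ \cite[Theorem 1]{BS1}. Thus $|{\rm tr}\,Df^3|=M-c^3/M>8-c^3/8$. This forces $s>0$, and hence
\begin{equation}\label{alow}
a>2+2c+2c^2.
\end{equation}

\subsection*{Step 2: an upper bound for the parameter}
We show that $a<\bar a:=2+2.26c+2.1c^2$.

For $n\ge2$ the numbers $k_n=\zeta_n-q$ satisfy $k_{n+1}=(\zeta_n+q)k_n+ck_{n-1}$. They are bounded, so they alternate in sign, and
\begin{equation}\label{alt}
(\zeta_n+q)|k_n|+|k_{n+1}|=c|k_{n-1}|.
\end{equation}
Likewise the numbers $\zeta_{-n}-p$ alternate in sign and decrease in modulus. In particular $u_3\le q\le u_2$, $u_{-3}\le|p|$, and $u_{-n}\le u_{-2}$ for $n\ge2$.

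By \eqref{system} and \eqref{alow}, $\sqrt2+0.45c\le u_{\pm1}\le4.07$ and $\gamma_{\pm2}\le2/3$. So $0.12\le\gamma_{\pm1}\le0.354$, and $|\zeta_0|=c|\gamma_1-\gamma_{-1}|/2\le0.12c$.

Let $r=\max(1,\sqrt{a/\bar a})$ and $v_n=u_n/r$. At the parameter $\bar a$ we have $q\le\bar q:=2+0.09c+0.68c^2$. Also $|p|=q-1+c$, and $q/a$, $|p|/a$ decrease with $a$. Hence
\begin{align*}
v_1^2&\le\bar a+v_2+0.12c^2,& v_2^2&\le\bar a+\bar q+cv_1,\\
v_{-1}^2&\le\bar a+0.12c+cv_{-2},& v_{-2}^2&\le\bar a+v_{-1}+c(\bar q-1+c).
\end{align*}
The reverse inequalities hold for
\[V_1=2+1.25c,\quad V_2=2+1.09c+0.72c^2-0.25c^3,\quad V_{-1}=1.42+1.8c,\quad V_{-2}=1.85+1.7c.\]
Considering the largest ratio $v_n/V_n$ shows that $v_n\le V_n$.

Apply $u\le(r^2m^2+u^2)/(2rm)$ to $u_1$ with $m=m_+=2+c$, and to $u_{-1}$ with $m=m_-=1.4+1.7c$. In the first equation of \eqref{system} the terms containing $\zeta_0$ then total at most $0.03c^2$. So
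\[a\le r\Theta+0.03c^2,\qquad\Theta=\frac{m_+^2+\bar a+V_2}{2m_+}+c\,\frac{m_-^2+\bar a+cV_{-2}}{2m_-}.\]
Expanding gives
\[\bar a-0.03c^2-\Theta=\frac{c\,(0.092+1.09c-1.676c^2+1.546c^3)}{4m_+m_-}>0.\]
Thus $a<r\bar a$, which implies $r=1$ and $a<\bar a$.

\subsection*{Step 3: the case $c\ge0.01$}
We have $s(s+1-c)\le0.26c+0.1c^2$, so $s\le0.26c+0.36c^2$. Step 1 gives
\[M\le8+6.24c+10.75c^2+4.37c^3+6.05c^4\le W^3,\qquad W=2+0.52c+0.78c^2.\]
By \eqref{alow}, $q\ge2+2c^2/(3+1.45c)$. From $\lambda=2q+c/\lambda$ and $\lambda_P=2|p|+c/\lambda_P$ we get
\[\sqrt\lambda\ge\Lambda:=2+0.05c+0.2c^2,\qquad\lambda_P\ge\Lambda_P:=2+2.5c+0.5c^2.\]
For fixed $c$, $\chi$ increases with $\alpha$ and $\alpha_P$. So $\chi>\log W$ follows from
\[F_1(c)\log(W/\Lambda)<\log(\Lambda_P/W),\qquad F_1(c)=\frac{\log(\Lambda_P/c)}{2\log\Lambda}.\]
Use $2(x-y)/(x+y)\le\log(x/y)\le(x-y)/\sqrt{xy}$ for $x>y$, and $\sqrt{W\Lambda}\ge2+0.28c+0.44c^2$. It then suffices that $F_1F_2<1$, where
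\[F_2(c)=\frac{0.47+0.58c}{1.98-0.28c}\cdot\frac{4+3.02c+1.28c^2}{4+0.56c+0.88c^2}.\]
On $(0,1]$, $F_1$ decreases and $F_2$ increases. In the following table, the product of $F_1$ at a node and $F_2$ at the next node is below $0.99$, which settles this case.
\[\begin{array}{c|ccccccc}
c&0.01&0.04&0.2&0.5&0.75&0.9&1\\\hline
F_1\le&3.83&2.86&1.81&1.31&1.12&1.04&\\
F_2\le&&0.257&0.342&0.536&0.727&0.854&0.943
\end{array}\]

\subsection*{Step 4: the case $c\le0.01$}
Put $L=1+\beta/\alpha>4.5$, so that $\chi=\alpha/2+(\alpha_P-\alpha/2)/L$. Write $L=N+\phi$ with an integer $N\ge4$ and $\frac12\le\phi<\frac32$. Let $x$ be the orbit of period $N$ whose only minus sign in a period is at site $1$. We must show
\begin{equation}\label{goal}
\log(M^2/\lambda^N)<2(\alpha_P-\alpha/2)N/L.
\end{equation}

\emph{Preliminary bounds.} The estimates above, \eqref{alt} and $u_1^2-q^2=k_2+c(q-\zeta_0)$ give
\begin{gather*}
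2\le q\le2.001,\qquad 4+0.249c\le\lambda\le4+0.45c,\qquad 2+2.5c\le\lambda_P\le2.027,\\
0.99c\le k_2\le1.01c,\qquad\textstyle\sum_{n\ge3}|k_n|\le0.003c,\qquad q+0.74c\le u_1\le2.013,\\
1.847\le u_{-2}\le1.867,\qquad u_{-n}\ge0.36,\qquad e_n\ge0.98\lambda^{-n}\quad(n\geq1).
\end{gather*}
Start from $|x_n|\le2.02$ and $x_0\ge\zeta_0$. The orbit equation gives, in turn, $x_{N-1}\ge1.413$, $x_n\ge1.847$ for $2\le n\le N-2$, $|x_1|\ge1.961$, $x_0\le0.22$, $x_{N-1}\le1.498$ and $x_{N-2}\le1.882$.

The sites $N-1,N,N+1$ yield
\[X^+\ge7.9\lambda^{-N}\ge0.97\cdot4^\phi c.\]
In particular $z_0\ge13.9c$. Since $0<d_{-2}\le3.75$ and $(x_{-1}+u_{-1})d_{-1}=z_0-cd_{-2}$, we have $0<d_{-1}\le z_0/2.82$. Using $e_{-1}\le0.354c$, $e_{-2}\le0.096c^2$ and $e_{-n-1}\le0.014e_{-n}$, we get $X^-\le0.045cz_0^2+1.38c^2$. Hence
\begin{equation}\label{T1}
\log(z_0^2/X^+)\le(0.046+1.43\cdot4^{-\phi})c.
\end{equation}
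By \eqref{X}, $d_1=X^++c\gamma_1z_0\le1.03X^+$, and so
\begin{equation}\label{d2}
-d_2=(u_1+|x_1|)X^+-c\gamma_1z_0(d_1-c\gamma_2)\ge(u_1+|x_1|-0.06c)X^+.
\end{equation}

Put $y_n=q-x_n$. Then $y_2\ge6.5c$, and $y_{n+1}=(q+x_n)y_n+cy_{n-1}\ge3.4y_n$ for $2\le n<N$. Also $y_{N-2}\le0.154$, $y_{N-1}\le0.588$, $y_N\le2.003$ and $y_1\le4.015$.

\emph{The multiplier.} We have $M=|J_0\cdots J_{N-1}|$, where $J_n=2x_n+c/J_{n-1}$ is the periodic solution with $J_{N-1}\in[2.8,4.1]$. This interval is mapped into itself over a period. The bounds above give $-4.03\le J_1\le-3.88$, $J_2\ge3.69$ and $\lambda\ge J_2\ge\dots\ge J_{N-1}$. Moreover
\[|J_0J_1|=2|x_1|\left(2z_0+c\Big(\frac1{J_{-1}}-\gamma_{-1}\Big)+c\Big(\gamma_1-\frac1{2|x_1|}\Big)\right)\le4|x_1|z_0,\]
because $d_{-1}>0$ and $2d_1\ge c\gamma_2$.

Let $R_n=d_{n+1}/d_n=\zeta_n+x_n+c/R_{n-1}$. By \eqref{d2}, $R_2\ge\lambda-y_2+0.47c$. Inductively, $0<R_n\le\lambda$ and $R_{n+1}\ge\lambda-y_{n+1}+k_{n+1}$ for $2\le n<N$. Since $d_{N+1}=d_2R_2\cdots R_N$,
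\[\frac{M^2}{\lambda^N}\le\frac{z_0^2}{X^+}\cdot\frac{X^+|d_{N+1}|}{|d_2|}\cdot\frac4\lambda\cdot\frac{4x_1^2}{\lambda R_2}\cdot\prod_{n=2}^{N-1}\frac{J_n^2}{\lambda R_{n+1}}.\]
The first factor is bounded by \eqref{T1}. By \eqref{d2} the second is at most $1-0.16c$. The third is at most $1-0.06c$. For the others use
\[x_n^2=q^2-y_{n+1}+cy_{n-1},\quad 4q^2=\lambda^2-2c+\frac{c^2}{\lambda^2},\quad J_n^2=4x_n^2+\frac{2cJ_n}{J_{n-1}}-\frac{c^2}{J_{n-1}^2}.\]
These give
\begin{gather*}
4x_1^2-\lambda R_2\le4.21c,\qquad\lambda R_2\ge15.38,\qquad J_2^2-\lambda R_3\le12.52c,\qquad\lambda R_3\ge13.64,\\
J_n^2-\lambda R_{n+1}\le0.45cy_{n+1}+4cy_{n-1}+\lambda|k_{n+1}|\qquad(3\le n<N).
\end{gather*}
So the logarithms of the fourth factor, of the factor $n=2$, and of the remaining product are at most $0.28c$, $0.92c$ and $0.25c$. Altogether,
\[\log(M^2/\lambda^N)\le(1.3+1.43\cdot4^{-\phi})c.\]

On the other hand $\alpha_P-\alpha/2\ge1.185c$ and $N/L\ge4/(4+\phi)\ge0.96-0.16\phi$. The inequality
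\[1.3+1.43\cdot4^{-\phi}<2.37(0.96-0.16\phi)\]
holds at $\phi=\frac12$ and $\phi=\frac32$, and hence between them by convexity. This proves \eqref{goal}. \qed

\end{document}
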